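\documentclass[11pt]{amsproc}
\usepackage{amsfonts}
\usepackage{amsmath,amstext,amsbsy,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mb}{\overline M}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
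\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Genus one invariants of quiver varieties]{Traces of the quantum Laplace-Beltrami operator and genus one invariants of quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Laplace-Beltrami operators, Gromov-Witten invariants, quiver varieties, Hilbert schemes, symplectic resolutions}
\subjclass[2020]{Primary: 14N35; Secondary: 14C05, 14D21, 05E05}

\begin{abstract}
We compute the equivariant genus one Gromov-Witten invariants, with divisor insertions, of every conical symplectic resolution. They are weighted sums of traces of the genus zero operator, which for the Hilbert scheme of the plane is a deformation of the Laplace-Beltrami operator of Jack polynomials. For these invariants this answers the question of Iribar L\'opez, Pandharipande and Tseng on the genus one theory of general Nakajima quiver varieties. As applications we obtain closed formulas for Dynkin quivers, for Hilbert schemes of resolved Kleinian singularities, and for instanton moduli spaces of any rank. The rank one case gives a new proof of their formula for the plane.
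\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda=\Q[p_1,p_2,\dots]$, and put $h_{-k}=p_k$ and $h_k=k\,\partial/\partial p_k$ for $k>0$. With $\hbar=t_1+t_2$ and $z=-q$, the quantum Laplace-Beltrami operator
\begin{equation}\label{E:M}
\begin{split}
\mathsf M={}&\frac\hbar2\sum_{k\geq1}\Big(k\frac{z^k+1}{z^k-1}-\frac{z+1}{z-1}\Big)h_{-k}h_k\\
&+\frac12\sum_{k,l\geq1}\big(t_1t_2\,h_{-k}h_{-l}h_{k+l}-h_{-k-l}h_kh_l\big)
\end{split}
\end{equation}
describes the rational curves in the Hilbert scheme $\Hilb^n(\C^2)$. Okounkov and Pandharipande \cite{OP} showed that its restriction to the degree $n$ part $\Lambda_n$ is quantum multiplication by the tautological divisor $D$. At $q=0$, up to rescaling and a multiple of the degree operator, it is the operator studied by Cai and Jing \cite{CJ}, whose eigenvectors are the Jack functions of parameter $-t_1/t_2$. Maulik and Okounkov \cite{MO} found the analogue of \eqref{E:M} for all Nakajima quiver varieties.

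Much less is known in genus one. Put $\cP=\prod_{k\geq1}(1-Q^k)^{-1}$. Iribar L\'opez, Pandharipande and Tseng \cite{IPT} proved that
\begin{equation}\label{E:IPT}
\sum_nQ^n\langle D\rangle_1^{\Hilb^n(\C^2)}
=-\frac{\hbar}{24\,t_1t_2}(1+\log\cP)\sum_nQ^n\tr(\mathsf M\,|\,\Lambda_n).
\end{equation}
Their proof passes to families of local elliptic curves and evaluates Hodge integrals there, so it is special to this geometry. They ask for the structure of the genus one theory of more general Nakajima varieties. When quantum cohomology is semisimple, Givental's formula \cite{Gi} applies in principle, but it involves an $R$-matrix that has no known closed form even for $\Hilb^n(\C^2)$.

In this paper we find the analogue of \eqref{E:IPT} for every Nakajima variety, and more generally for every conical symplectic resolution $\pi:X\to X_0$ with the action of a torus $T$. Our formula loosely parallels the idea in \cite{CJ} of writing the Laplace-Beltrami operator in Heisenberg form and extracting what is needed from its triangular action, without knowing the eigenvectors. For general $X$ an analogous triangular structure comes from the strata of $X_0$. The coefficient $\Theta_\beta$ of $q^\beta$ in the genus zero operator acts on the cohomology of each fiber of $\pi$, and only the traces of these actions enter. We show that the genus one invariant in a nonzero class $\beta$ is
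\begin{equation}\label{E:intro}
F_\beta=-\frac{\hbar}{24}\sum_{O}\frac{\tr\big(\Theta_\beta\,|\,H^*(\pi^{-1}(x_O))\big)}{w_O}.
\end{equation}
Here $O$ runs over the one-dimensional $T$-orbits in $X_0$, $x_O$ is a point of $O$, and $w_O$ is the weight of $O$. A family of orbits is counted by its Euler characteristic. We assume neither semisimplicity nor isolated fixed points. From \eqref{E:intro} we derive

(i) a finite formula for every quiver variety, which shows that its genus one divisor series is a rational function of the quantum parameters;

(ii) a formula of Freudenthal type for Dynkin quivers;

(iii) closed formulas for Hilbert schemes of resolved Kleinian singularities and for instanton moduli spaces, containing \eqref{E:IPT} as the simplest case.

Formula \eqref{E:intro} gives all genus one invariants with divisor insertions. We do not treat insertions of higher degree, or higher genus.

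Several ingredients of the proof are known. Reduced classes of symplectic resolutions come from \cite{OP,BMO}. Computing an equivariant integral on a quotient at infinity is the idea of Kalkman's formula \cite{Kal}. It is also standard that a trivial direction in the target contributes a factor containing the Hodge class, and that this class reduces genus one to genus zero. Our sum over orbits plays the role of the one-dimensional part of Ohmoto's equivariant Chern-MacPherson class \cite{Oh}, although we do not use that theory.

Section 2 collects background on symplectic resolutions. In section 3 we state the trace formula and prove a Lefschetz formula for slices of a cone. In section 4 we obtain a recursion for reduced classes, which completes the proof. Section 5 contains the applications.

\section{Symplectic resolutions}

Chow groups and cohomology have rational coefficients. A character of a torus is identified with its first Chern class, and a function has weight $w$ if $g(tx)=w(t)g(x)$. Traces on cohomology are supertraces. We write $\int\psi\,d\chi$ for the integral of a constructible function against the Euler characteristic.

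A \emph{cone} is an affine variety $B$ with an action of a torus $T$ such that some cocharacter $\xi$ contracts $B$ to a point $0$ as $t\to0$. We call $\xi$ \emph{contracting}, and put $B^\circ=B\setminus\{0\}$.

\begin{definition}
A \emph{conical symplectic resolution} is a smooth symplectic variety $X$ with an action of $T$ such that $\pi:X\to X_0=\operatorname{Spec}H^0(X,\cO)$ is projective and birational, $X_0$ is a cone, and the symplectic form is an equivariant map $\Lambda^2T_X\to\cO\otimes\hbar$ for a character $\hbar$ which is positive on some contracting cocharacter.
\end{definition}

Smooth Nakajima varieties are examples. The variety $X$ retracts onto $\pi^{-1}(0)$, and every connected complete curve in $X$ lies in a fiber of $\pi$. For $\beta\neq0$ define, by equivariant localization,
$$F_\beta=\int_{[\Mb_{1,0}(X,\beta)]^{vir}}1,\qquad F(X)=\sum_{\beta\neq0}F_\beta\,q^\beta .$$
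The divisor equation gives $\langle D_1,\dots,D_k\rangle_{1,\beta}=F_\beta\prod_i(D_i\cdot\beta)$. The remaining term is classical: $\langle D\rangle_{1,0}=-\frac1{24}\int_XD\,c_{top-1}(T_X)$.

We need the twistor deformation \cite{Ka,Nam} and its relation to reduced virtual classes.

\begin{theorem}\cite{BMO,MO}\label{T:twistor}
There is a smooth quasi-projective $T$-variety $\cX$ with a smooth function $\zeta:\cX\to\A^1$ of weight $\hbar$, such that $\zeta^{-1}(0)=X$, the other fibers are affine, and every function on $X$ extends to $\cX$. For $\beta\neq0$ the virtual class of the space of stable maps to the fibers of $\zeta$ is the reduced class $[\Mb_{g,k}(X,\beta)]^{red}$, and
$$[\Mb_{g,k}(X,\beta)]^{vir}=\hbar\,[\Mb_{g,k}(X,\beta)]^{red}.$$
\end{theorem}

The push-forward $\Theta_\beta=\ev_*[\Mb_{0,2}(X,\beta)]^{red}$ is a cycle of dimension $\dim X$ on $X\times_{X_0}X$. Quantum multiplication by a divisor is
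$$D\star{}=D\cup{}+\hbar\sum_{\beta\neq0}(D\cdot\beta)\,q^\beta\,\Theta_\beta .$$

Let $p:Z\to B$ be any proper map with $Z$ smooth of dimension $m$. A class $\Gamma\in A_m(Z\times_BZ)$ defines an endomorphism of $Rp_*\Q$, see \cite[\S8.6]{CG}. This construction commutes with a base change $B'\to B$ for which $Z\times_BB'$ is smooth, $\Gamma$ being replaced by its Gysin pull-back. Let $\varphi_\Gamma(x)$ be the trace of $\Gamma$ on the stalk $H^*(p^{-1}(x))$. For $U\subset B$ locally closed,
\begin{equation}\label{E:stalks}
\tr\big(\Gamma\,|\,H_c^*(p^{-1}U)\big)=\int_U\varphi_\Gamma\,d\chi ,
\end{equation}
as one sees by splitting the cohomology sheaves into generalized eigenspaces.

\begin{definition}
The \emph{trace function} of the class $\beta$ is the $T$-invariant constructible function $\varphi_\beta=\varphi_{\Theta_\beta}$ on $X_0$. We put
$$\varphi=\sum_{\beta\ne0}q^\beta\varphi_\beta,\qquad
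\Tr(X)=\varphi(0)=\sum_{\beta\neq0}q^\beta\tr\big(\Theta_\beta\,|\,H^*(X)\big).$$
\end{definition}

The other values of $\varphi$ are computed from local models.

\begin{lemma}\label{L:local}
Suppose that, \'etale locally near $x\in X_0$, the map $\pi$ is the product of a vector space and conical symplectic resolutions $X^1,\dots,X^k$, with $x$ corresponding to the origin. Then
$$\varphi(x)=\sum_i\Tr(X^i)\prod_{j\neq i}\chi(X^j),$$
where each curve class of $X^i$ is replaced by its image in $X$.
\end{lemma}

\begin{proof}
The reduced class comes from a perfect obstruction theory on $\Mb_{0,2}(X,\beta)$, which differs from the usual one by a trivial line. It depends only on the $K$-theory class of this obstruction theory \cite{Si}, and so it commutes with \'etale base change on $X_0$. On a product, a class with nonzero degree in two factors has a second trivial factor in its obstruction, and its nonequivariant reduced class vanishes, as in \cite[\S3.5]{OP}. A class with nonzero degree only in $X^i$ contributes the cycle $\Theta$ of $X^i$ times the diagonals of the other factors. Now take traces.
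\end{proof}

For a Nakajima variety $\cM(\bv,\bw)$ with vertex set $I$, we record a curve class by its degrees on the tautological bundles, so that $\beta\in\Z^I$. With our sign for $\hbar$, the genus zero theory is as follows.

\begin{theorem}\cite[Chapters 10 and 14]{MO}\label{T:MO}
For a smooth Nakajima variety there are finitely many nonzero $\al\in\Z^I$, signs $\epsilon_\al$, and operators $\Omega_\al$ on $H^*(X)$ such that
$$\sum_{\beta\neq0}q^\beta\Theta_\beta=\sum_\al\Omega_\al\log(1-\epsilon_\al q^\al).$$
Up to a scalar, fixed by $\Omega_\al1=0$, the operator $\Omega_\al$ is the term of the Casimir element attached to the root $\al$. In particular:

(1) Let the quiver be of type $ADE$, with the standard stability condition, and let $\mu=\sum_iw_i\Lambda_i-\sum_iv_i\al_i$ be dominant. Then $\al$ runs over the positive roots, $\epsilon_\al=(-1)^{(\mu,\al)}$, and $\Omega_\al=f_\al e_\al$ for the action of the simple Lie algebra on $\bigoplus_\bv H^*(\cM(\bv,\bw))$; see also \cite{Mc}.

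(2) For the instanton spaces $\cM(r,n)$ with $r\geq2$, one has $\bigoplus_nH^*(\cM(r,n))=\Lambda^{\otimes r}$ and
$$\sum_{\beta\neq0}q^\beta\Theta_\beta=\sum_{k\geq1}\log(1-z^k)\,b_{-k}b_k,\qquad b_k=\sum_{i=1}^rh_k^{(i)},\quad z=(-1)^rq.$$
\end{theorem}

\section{Trace formula for genus one invariants}

Let $B$ be a cone. If the orbit of $x\in B$ is one-dimensional, then its stabilizer is $\ker w$ for a unique character $w$ that is positive on the contracting cocharacters. Let $B_w$ be the variety of orbits with stabilizer $\ker w$. Only finitely many $w$ occur.

\begin{definition}
For a $T$-invariant constructible function $\psi$ on $B$, set
$$\Xi(\psi)=\sum_w\frac1w\int_{B_w}\psi\,d\chi .$$
\end{definition}

For example $\Xi(1_{\C^2})=1/t_1+1/t_2$. The value $\psi(0)$ does not affect $\Xi(\psi)$. We can now state \eqref{E:intro} precisely.

\begin{theorem}\label{T:main}
For every conical symplectic resolution and every $\beta\neq0$,
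$$F_\beta=-\frac{\hbar}{24}\,\Xi(\varphi_\beta).$$
\end{theorem}

To prove Theorem \ref{T:main} we restrict to a contracting cocharacter and cut the cone by hypersurfaces. First we describe $\Xi$ in these terms.

\begin{lemma}\label{L:slices}
Let $\xi$ be contracting, and let $g_1,\dots,g_n$ be functions on $B$ of the same $\xi$-weight $N>0$ with no common zero in $B^\circ$. Put
$$B_j=\{g_1=\dots=g_j=0,\ g_{j+1}=1\}\qquad(0\leq j<n).$$
Then the value of the rational function $\Xi(\psi)$ at $\xi$ is
$\frac1N\sum_j\int_{B_j}\psi\,d\chi$.
\end{lemma}

\begin{proof}
Let $e(x)$ be the order of the stabilizer of $x$ in $\xi(\C^*)$, counted in $\C^*$. The $\xi$-orbit of $x\in B^\circ$ meets exactly one $B_j$, in $N/e(x)$ points. So the given sum is the integral of $\psi/e$ over the variety $B^\circ/\C^*$. The torus $T$ acts on this variety and preserves $\psi/e$, so only its fixed points contribute. These are the one-dimensional $T$-orbits, and $e=w(\xi)$ on $B_w$.
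\end{proof}

\begin{lemma}\label{L:rules}
(1) If $\sigma$ is a finite equivariant map of cones, then $\Xi(\sigma_*\psi)=\Xi(\psi)$.

(2) On a product of cones with a common contracting cocharacter,
$$\Xi(\psi\boxtimes\psi')=\Xi(\psi)\,\psi'(0)+\psi(0)\,\Xi(\psi').$$
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{L:slices} to functions $g_j$ on the target and to their pull-backs. For (2), Lemma \ref{L:slices} shows that we may compute with $T\times T$ and then restrict to the diagonal. Every one-dimensional orbit of $T\times T$ lies in $B\times0$ or in $0\times B'$.
\end{proof}

By (1), in Theorem \ref{T:main} we may replace $X_0$ by any cone to which it maps finitely.

For the rest of this section $T=\C^*$, with equivariant parameter $s$. If $M\to B^\circ$ is proper and equivariant, then $[M/\C^*]$ is a proper Deligne-Mumford stack. A class $a\in A_1^{\C^*}(M)$ is a zero-cycle on this stack, and we write $\deg a$ for its degree.

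\begin{lemma}\label{L:degree}
Let $M\to B$ be proper and equivariant, and let $M^\circ$ be the preimage of $B^\circ$. For $a\in A_1^{\C^*}(M)$ we have $\int a=s^{-1}\deg(a|_{M^\circ})$.
\end{lemma}

\begin{proof}
Both sides are unchanged by proper push-forward. Functions $g_j$ as in Lemma \ref{L:slices} give a finite map $B\to\A^n$, so we may take $M=B=\A^n$ with all weights equal to $N$. Then $A_1^{\C^*}(\A^n)$ is spanned by a line, whose integral is $1/(Ns)$ and whose degree is $1/N$.
\end{proof}

The next lemma evaluates the degrees that will occur.

\begin{lemma}\label{L:lefschetz}
Let $Z$ be a smooth $\C^*$-variety of dimension $m$, and let $p:Z\to B^\circ$ be proper and equivariant. Let $g$ be a function of weight $N>0$ on $B$ such that $g\circ p:Z\to\A^1$ is smooth. Let $\delta:Z\to Z\times_{\A^1}Z$ be the fiberwise diagonal. Then for $\Gamma\in A_m^{\C^*}(Z\times_BZ)$,
$$\deg\delta^!\Gamma=\frac1N\int_{\{g=1\}}\varphi_\Gamma\,d\chi .$$
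\end{lemma}

\begin{proof}
Make the base change $g=u^N$, with $u$ of weight one. It is finite and flat of degree $N$, so it multiplies the left side by $N$. The new $Z$ is smooth over the $u$-line, and the slice $\{u=1\}$ with its trace function is the old slice $\{g=1\}$. Thus we may assume $N=1$.

Let $Z'=\{g=0\}\subset Z$ and $\Gamma'=g^!\Gamma$, the Gysin restriction to $g=0$. The stacks $Y=[Z/\C^*]$ and $Y'=[Z'/\C^*]$ are smooth and proper, and $Y\setminus Y'$ is the variety $p^{-1}\{g=1\}$. The class $\Gamma$ is a correspondence on $Y$ over $[B^\circ/\C^*]$, and its restriction to $Y'$ is $\Gamma'$. By the exact sequence of the pair $(Y,Y')$ and \eqref{E:stalks},
\begin{equation}\label{E:pair}
\tr\big(\Gamma\,|\,H^*(Y)\big)-\tr\big(\Gamma'\,|\,H^*(Y')\big)=\int_{\{g=1\}}\varphi_\Gamma\,d\chi .
\end{equation}

Consider the smooth stacks
$$W=[(Z\times_{\A^1}Z)/\C^*],\qquad W'=[(Z'\times Z')/\C^*],$$
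the inclusion $i:W'\to W$, and the projections $h:W\to Y\times Y$ and $h':W'\to Y'\times Y'$. The fiber product of $h$ with the diagonal $\Delta_Y$ is the quotient by $\C^*$ of
$$\{(y,t)\in Z\times\C^*:\ g(ty)=g(y)\}=\{(t-1)\,g(y)=0\}.$$
This is a reduced divisor, the union of $Z\times\{1\}$ and $Z'\times\C^*$, and it has the expected dimension. The first part maps to $W$ by $\delta$. The second is the fiber product of the smooth map $h'$ with $\Delta_{Y'}$. Hence in $H^*(W)$
$$h^*[\Delta_Y]=\delta_*1+i_*h'^*[\Delta_{Y'}].$$
We evaluate this identity on $\Gamma$, which is a cycle with proper support in $W$. By the Lefschetz formula on $Y$ and on $Y'$ we get
$$\tr\big(\Gamma\,|\,H^*(Y)\big)=\deg\delta^!\Gamma+\tr\big(\Gamma'\,|\,H^*(Y')\big).$$
Comparison with \eqref{E:pair} proves the lemma.
\end{proof}

\section{Recursion formula for reduced classes}

Let $n=\dim X$. Fix a contracting cocharacter $\xi$ with $\hbar(\xi)>0$, and work equivariantly for this $\C^*$. Choose $N$ so that the functions of weight $N$ on $X_0$ have no common zero in $X_0^\circ$, and let $g_1,\dots,g_n$ be general such functions. Put
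$$Z_j=\{g_1=\dots=g_j=0\}\subset X\setminus\pi^{-1}(0).$$
As $X_0^\circ/\C^*$ has dimension $n-1$, the set $Z_n$ is empty. By Bertini's theorem each $Z_j$ is smooth of codimension $j$, and $dg_{j+1}$ does not vanish on $Z_j$ along $Z_{j+1}$. Away from $Z_{j+1}$ it is nonzero on the vector field of the action. Therefore $g_{j+1}:Z_j\to\A^1$ is smooth.

Extend the $g_i$ to functions of weight $N$ on $\cX$. For $j<n$, let $\cZ_j\subset\cX$ be the locus where $g_1=\dots=g_j=0$, some $g_i$ is nonzero, and the differentials $d\zeta,dg_1,\dots,dg_{j+1}$ are independent. Then $\cZ_j\cap X=Z_j$, and both maps
$$\zeta:\cZ_j\to\A^1,\qquad(\zeta,g_{j+1}):\cZ_j\to\A^2$$
are smooth.

Let $M_j$ be the stack of one-pointed genus one stable maps to $\cZ_j$ of total class $\beta$, and let $M_n$ be empty. All these maps land in $Z_j$, because the nonzero fibers of $\zeta$ are affine. In particular $[M_j/\C^*]$ is proper. Since functions are constant on stable maps, $M_j$ is the space of stable maps to the fibers of either of the two smooth maps above. It therefore carries two virtual classes: $[M_j]$, relative to $\A^1$, of dimension $2$, and $[M_j]'$, relative to $\A^2$, of dimension $3$. By Theorem \ref{T:twistor}, $[M_0]$ is the restriction of the reduced class to the maps lying over $X_0^\circ$.

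Let $\mathbb E$ be the Hodge line bundle and $\la=c_1(\mathbb E)$.

\begin{proposition}\label{P:step}
For $0\leq j<n$ we have in $A_2^{\C^*}(M_j)$
$$[M_j]=[M_{j+1}]-\la\cap[M_j]'.$$
\end{proposition}

\begin{proof}
Write $\cO(N)$ for the trivial line bundle of weight $N$. The differential of $g_{j+1}$ gives an exact sequence
$$0\to T_{\cZ_j/\A^2}\to T_{\cZ_j/\A^1}\to\cO(N)\to0 .$$
Pull it back to the universal curve and push it forward to $M_j$. The last term contributes $\cO(N)$ in degree zero and $\mathbb E^\vee\otimes\cO(N)$ in degree one. The former is the tangent line of the second factor of $\A^2$. So, regarded as obstruction theories relative to $\A^1$, the theory of $[M_j]'$ embeds in that of $[M_j]$ with excess bundle $\mathbb E^\vee\otimes\cO(N)$. The excess formula gives
$$[M_j]=(Ns-\la)\cap[M_j]'.$$
The zero locus of $g_{j+1}$ in $M_j$ is $M_{j+1}$, and relative virtual classes commute with base change \cite{BF}. Hence $Ns\cap[M_j]'=[M_{j+1}]$.
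\end{proof}

Fix an equivariant ample divisor $D$, and put $a_j=\deg(\ev^*D\cap[M_j])$. Let $B_j\subset X_0$ be the slices of Lemma \ref{L:slices}.

\begin{proposition}\label{P:recursion}
We have $a_n=0$ and
$$a_j=a_{j+1}-\frac{D\cdot\beta}{24N}\int_{B_j}\varphi_\beta\,d\chi .$$
\end{proposition}

\begin{proof}
By Proposition \ref{P:step}, we must compute the degree of $\la\,\ev^*D\cap[M_j]'$. The class $\la$ is pulled back from $\Mb_{1,1}$, where it is $\frac1{24}$ times the image of the gluing map $\Mb_{0,3}\to\Mb_{1,1}$. We apply the gluing axiom \cite{B} to the family $\cZ_j\to\A^2$, and then remove the first marking by the divisor equation. This gives
$$\deg\big(\la\,\ev^*D\cap[M_j]'\big)=\frac{D\cdot\beta}{24}\,\deg\delta^!\Gamma_j ,$$
where $\Gamma_j=\ev_*[\Mb_{0,2}(\cZ_j/\A^2,\beta)]^{vir}$ and $\delta$ is the diagonal relative to $\A^2$.

The class $\Gamma_j$ has dimension $n-j$ and is supported on $Z_j\times_{X_0}Z_j$. Since it lies over $\zeta=0$, we may take for $\delta$ the diagonal of $Z_j$ relative to $g_{j+1}$. In genus zero there is no excess bundle, so the virtual classes relative to $\A^1$ and to $\A^2$ agree. It follows that $\Gamma_0$ is the restriction of $\Theta_\beta$ and that $\Gamma_{j+1}=g_{j+1}^!\Gamma_j$. By base change, $\Gamma_j$ acts on each fiber of $Z_j\to X_0$ as $\Theta_\beta$ does. Lemma \ref{L:lefschetz} now gives $\deg\delta^!\Gamma_j=\frac1N\int_{B_j}\varphi_\beta\,d\chi$.
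\end{proof}

We can now finish the proof of Theorem \ref{T:main}. Summing the recursion and using Lemma \ref{L:slices}, we find
$$a_0=-\frac{D\cdot\beta}{24}\,\Xi(\varphi_\beta)(\xi).$$
By Theorem \ref{T:twistor} and Lemma \ref{L:degree}, the value at $\xi$ of $\langle D\rangle_{1,\beta}=(D\cdot\beta)F_\beta$ is $\hbar(\xi)\,a_0$. For an effective class we have $D\cdot\beta>0$, so the two sides of Theorem \ref{T:main} agree at $\xi$. The admissible $\xi$ are the lattice points of a nonempty open cone, so the two rational functions are equal. \qed

\medskip

The same recursion in degree zero identifies $\Xi$ with a Chern number. Here $\pi_*1$ is the function $x\mapsto\chi(\pi^{-1}(x))$.

\begin{corollary}\label{C:chern}
We have $\Xi(\pi_*1)=\int_Xc_{n-1}(T_X)$.
\end{corollary}

\begin{proof}
Let $m=n-j$ and let $K$ be the relative tangent bundle of $g_{j+1}:Z_j\to\A^1$. Then
$$c_{m-1}(T_{Z_j})=c_{m-1}(K)+Ns\,c_{m-2}(K).$$
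The second term is the push-forward of $c_{m-2}(T_{Z_{j+1}})$. The first is $\delta^!$ of the diagonal, whose trace function is $\pi_*1$. Apply Lemmas \ref{L:lefschetz}, \ref{L:degree} and \ref{L:slices}.
\end{proof}

Theorem \ref{T:main} can also be written in terms of the diagonal blocks of the genus zero operator. Since $\pi$ is semismall, $R\pi_*\C[n]=\bigoplus_i\mathrm{IC}_i\otimes V_i$ with distinct simple perverse sheaves $\mathrm{IC}_i$, and $\Theta_\beta$ acts on each $V_i$. Let $\chi_i$ be the stalk Euler characteristic of $\mathrm{IC}_i$.

\begin{corollary}\label{C:blocks}
We have $F_\beta=-\frac\hbar{24}\sum_i\Xi(\chi_i)\,\tr(\Theta_\beta\,|\,V_i)$.
\end{corollary}

\begin{proof}
As $n$ is even, $\varphi_\beta=\sum_i\tr(\Theta_\beta\,|\,V_i)\,\chi_i$.
\end{proof}

\section{Applications of the trace formula}

\subsection{Genus one invariants of quiver varieties}

Let $X=\cM(\bv,\bw)$ be a smooth Nakajima variety. Its affine quotient has finitely many strata $S_\tau$, indexed by the types of semisimple representations. A type $\tau$ lists the dimension vectors $\gamma_1,\dots,\gamma_k$ and the multiplicities $v'_1,\dots,v'_k$ of the unframed simple summands.

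\'Etale locally near a point of $S_\tau$, the variety $X$ is the product of a vector space and a Nakajima variety $X^\tau$. The latter has $k$ vertices and dimension vector $(v'_i)$, see \cite{N1,CB,BS}. A curve of degree $\al\in\Z^k$ in $X^\tau$ has degree $\gamma^\tau(\al)=\sum_i\al_i\gamma_i$ in $X$. Let $\Omega^\tau_\al$ and $\epsilon^\tau_\al$ be the data of Theorem \ref{T:MO} for $X^\tau$.

\begin{theorem}\label{T:quiver}
For every smooth Nakajima variety,
$$F(X)=-\frac\hbar{24}\sum_\tau\Xi(1_{S_\tau})\sum_\al\tr(\Omega^\tau_\al)\,\log\big(1-\epsilon^\tau_\al\,q^{\gamma^\tau(\al)}\big).$$
Both sums are finite. In particular, every genus one series with at least one insertion, all of them tautological divisors, is a rational function of $q$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:local}, the function $\varphi$ is equal to $\Tr(X^\tau)$ on $S_\tau$. Apply Theorems \ref{T:main} and \ref{T:MO}. A divisor insertion acts on $F(X)$ as a logarithmic derivative in $q$.
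\end{proof}

For Dynkin quivers the sum over strata can be carried out. Put
$$c(\bv)=\int_{\cM(\bv,\bw)}c_{top-1},$$
with $c(\bv)=0$ if the variety is empty or a point.

\begin{theorem}\label{T:dynkin}
In the situation of Theorem \ref{T:MO}(1),
$$F(\cM(\bv,\bw))=-\frac\hbar{24}\sum_{\al>0}\log\big(1-(-1)^{(\mu,\al)}q^\al\big)\sum_{k\geq1}(\mu+k\al,\al)\,c(\bv-k\al).$$
\end{theorem}

\begin{proof}
The strata are the regular loci $\cM_0^{reg}(\bv_0,\bw)$. At a point $x$ of such a stratum, the local model of $\cM(\bv,\bw)$ is $\cM(\bv-\bv_0,\bw-C\bv_0)$, where $C$ is the Cartan matrix \cite{N2}. It has the same weight $\mu$.

On a finite-dimensional module $V$, the relation $[e_\al,f_\al]=h_\al$ and the cyclic property of the trace give Freudenthal's identity
\begin{equation}\label{E:freud}
\tr\big(f_\al e_\al\,|\,V[\mu]\big)=\sum_{k\geq1}(\mu+k\al,\al)\dim V[\mu+k\al].
\end{equation}
For the module given by the local models, $\dim V[\mu+k\al]$ is the Euler characteristic of the fiber of $\cM(\bv-k\al,\bw)$ over $x$. Hence the coefficient of the $\al$-th logarithm in $\varphi$ is $\sum_k(\mu+k\al,\al)\,(\pi_{\bv-k\al})_*1$. Apply Theorem \ref{T:main} and Corollary \ref{C:chern}.
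\end{proof}

For example, $F=0$ for $T^*\mathbb P^m$. For $T^*\mathrm{Gr}(2,4)$, with framing weights $a_1,\dots,a_4$,
$$F=-\frac{\hbar}{12}\log(1-q)\sum_{i\neq j}\frac1{\hbar+a_i-a_j}.$$

\subsection{Closed formula for Hilbert schemes}

Let $G\subset SL_2(\C)$ be finite, and let $S\to S_0=\C^2/G$ be the minimal resolution, with $\ell$ exceptional curves. The torus is the maximal diagonal torus commuting with $G$, so $t_1=t_2$ in types $D$ and $E$. The trivial group is allowed. Write $\cP^r=\sum_m\mathsf p_r(m)Q^m$, so that $\chi(\Hilb^mS)=\mathsf p_{\ell+1}(m)$.

For the plane, \eqref{E:M} shows that
$$\sum_{\beta\neq0}q^\beta\Theta_\beta=\sum_k\log\frac{1-z^k}{1-z}\;h_{-k}h_k .$$
This operator is diagonal on the power sums $p_\mu$. Therefore
\begin{equation}\label{E:A}
\sum_nQ^n\Tr(\Hilb^n\C^2)=\cP A,\qquad A=\sum_{k\geq1}\frac{kQ^k}{1-Q^k}\log\frac{1-z^k}{1-z}.
\end{equation}
For general $S$, define the series $B$ by $\sum_nQ^n\Tr(\Hilb^nS)=\cP^{\ell+1}B$. It is determined by the genus zero theory.

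\begin{theorem}\label{T:hilb}
We have
$$\sum_nQ^nF(\Hilb^nS)=-\frac{\hbar^2}{24\,|G|\,t_1t_2}\,\cP^{\ell+1}\,(A+B\log\cP).$$
In type $A_\ell$, let $\mathsf s^\al$ denote the quantum parameter of a positive root $\al\in H_2(S)$. Then
$$B=(\ell+1)A+\sum_{\al>0}\sum_{k\in\Z}\sum_{j\geq1}(|k|+2j)\,Q^{j(j+|k|)}\log(1-z^k\mathsf s^\al).$$
\end{theorem}

\begin{proof}
The quotient map $\C^2\to S_0$ has degree $|G|$ away from the origin. By Lemma \ref{L:rules}(1),
$$\kappa:=\Xi(1_{S_0})=\frac{\hbar}{|G|\,t_1t_2}.$$
Let $\psi_n=\pi_*1$ on $\Sym^nS_0$, and put $\Psi=\sum_nQ^n\,\Xi(\psi_n)$. At a point $x=m[0]+\sum_i\mu_i[x_i]$, with distinct $x_i\neq0$, the local model is $\Hilb^mS\times\prod_i\Hilb^{\mu_i}\C^2$. Thus $\psi_n(x)=\mathsf p_{\ell+1}(m)\prod_i\mathsf p_1(\mu_i)$.

Let $\sigma_d:\Sym^{n-d}S_0\times S_0\to\Sym^nS_0$ be the finite map $(x,y)\mapsto x+d[y]$. Given series $U=\sum_{d\geq1}U_dQ^d$ and $V=\sum_{d\geq1}V_dQ^d$, let $\eta_d$ be the function on $S_0$ equal to $U_d$ on $S_0^\circ$ and to $V_d$ at $0$. Put
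$$\psi_n^{U,V}=\sum_d(\sigma_d)_*(\psi_{n-d}\boxtimes\eta_d).$$
The value $\psi_n^{U,V}(x)$ is a sum over the factors of $\psi_n(x)$. In each term one factor is changed: either $\mathsf p_1(\mu_i)$ becomes $[Q^{\mu_i}]\,\cP U$, or $\mathsf p_{\ell+1}(m)$ becomes $[Q^m]\,\cP^{\ell+1}V$. By Lemma \ref{L:rules},
\begin{equation}\label{E:UV}
\sum_nQ^n\,\Xi(\psi_n^{U,V})=V\Psi+\kappa\,U\,\cP^{\ell+1}.
\end{equation}

First take $U=Q\partial_Q\log\cP$ and $V=(\ell+1)U$. Then $\psi_n^{U,V}=n\psi_n$, and \eqref{E:UV} says that $Q\partial_Q(\Psi/\cP^{\ell+1})=\kappa U$. Since $\Psi$ has no constant term,
\begin{equation}\label{E:Psi}
\Psi=\kappa\,\cP^{\ell+1}\log\cP .
\end{equation}
Next take $U=A$ and $V=B$. By Lemma \ref{L:local}, $\psi_n^{A,B}=\varphi$. The first formula follows from Theorem \ref{T:main}, \eqref{E:UV} and \eqref{E:Psi}.

In type $A_\ell$, Maulik and Oblomkov \cite[Theorem 2.1]{MOb} identify $H^*(\Hilb^nS)$ with the weight space $\Lambda_0-n\delta$ of the basic representation of $\widehat{\mathfrak{gl}}_{\ell+1}$, where $\delta$ now denotes the basic imaginary root. They show that
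$$\sum_{\beta\neq0}q^\beta\Theta_\beta=\sum_{k\geq1}\log\frac{1-z^k}{1-z}\;\mathsf N_k+\sum_{\al>0}\sum_{k\in\Z}\log(1-z^k\mathsf s^\al)\,f_\gamma e_\gamma .$$
Here $\mathsf N_k$ is the sum of the operators $h_{-k}h_k$ over $\ell+1$ bosons, and $\gamma$ is the positive one of the affine roots $\pm(\al-k\delta)$. The first sum contributes $(\ell+1)A$ to $B$. For the second we use \eqref{E:freud}, which holds for real roots on integrable modules. We have $(\Lambda_0-n\delta+j\gamma,\gamma)=|k|+2j$, and the weight $\Lambda_0-n\delta+j\gamma$ has multiplicity $\mathsf p_{\ell+1}(n-j|k|-j^2)$. This gives the stated $B$.
\end{proof}

For $G=1$ we have $B=A$. Applying $q\partial_q$ then gives all terms of positive degree in \eqref{E:IPT}.

\begin{remark}
Let $m_k(\mu)$ be the multiplicity of $k$ in the partition $\mu$, and let $H_m=1+\frac12+\dots+\frac1m$. Using $\sum_mH_mx^m=-\log(1-x)/(1-x)$, one can rewrite \eqref{E:IPT} as
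$$\langle D\rangle_1=-\frac{\hbar}{24\,t_1t_2}\sum_{\mu\vdash n}\mathsf M_{\mu\mu}\sum_kH_{m_k(\mu)},$$
where $\mathsf M_{\mu\mu}$ is the coefficient of $p_\mu$ in $\mathsf Mp_\mu$. So the genus one series is a weighted sum of the diagonal entries of the Laplace-Beltrami operator, as Corollary \ref{C:blocks} predicts.
\end{remark}

\subsection{Closed formula for instanton moduli spaces}

Let $\cM(r,n)$ be the moduli space of framed torsion free sheaves of rank $r\geq2$ and charge $n$ on the plane. Let $a_1,\dots,a_r$ be the framing weights, and put $z=(-1)^rq$.

\begin{theorem}\label{T:instanton}
We have
\begin{align*}
\sum_nQ^nF(\cM(r,n))={}&-\frac{r\hbar}{24}\,\cP^r\Big(\sum_{k\geq1}\frac{kQ^k}{1-Q^k}\log(1-z^k)\Big)\\
&\times\Big(\frac{\hbar\,(1+r\log\cP)}{t_1t_2}+\sum_{i\neq j}\sum_{u,v\geq1}\frac{Q^{uv}}{a_i-a_j+ut_1+vt_2}\Big).
\end{align*}
\end{theorem}

We first evaluate the Chern numbers that enter.

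\begin{lemma}\label{L:kac}
The series $\Psi_r=\sum_nQ^n\int_{\cM(r,n)}c_{top-1}$ is given by
$$\Psi_r=\cP^r\Big(\frac{r\hbar\log\cP}{t_1t_2}+\sum_{i\neq j}\sum_{u,v\geq1}\frac{Q^{uv}}{a_i-a_j+ut_1+vt_2}\Big).$$
\end{lemma}

\begin{proof}
By localization, the integral is the sum of $1/w$ over all tangent weights $w$ at all fixed points. Put $x=e^{t_1}$ and $y=e^{t_2}$, and let $*$ invert $x$ and $y$. For a partition $\nu$ put $E_\nu=(1-y)\sum_{i\geq1}x^{\nu_i}y^{i-1}$, which is a polynomial. The fixed points are the $r$-tuples of partitions $(\nu^1,\dots,\nu^r)$, and the tangent character is \cite{NY}
$$\sum_{i,j}e^{a_i-a_j}N_{\nu^i\nu^j},\qquad N_{\nu\rho}=\frac{xy\,(1-E_\nu^*E_\rho)}{(1-x)(1-y)}.$$
By Corollary \ref{C:chern} and \eqref{E:Psi} with $G=1$, the terms with $i=j$ contribute $r\hbar\,\cP^r\log\cP/(t_1t_2)$.

For $i\neq j$ we average over independent partitions, each with weight $Q^{|\nu|}/\cP$. Write $(a)_\infty=\prod_{k\geq0}(1-aQ^k)$. The average of $x^{\nu_i}$ is $\prod_{k\geq i}(1-Q^k)/(1-xQ^k)$, so the $q$-binomial theorem gives
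$$\langle E\rangle=\frac{(Q)_\infty(xyQ)_\infty}{(xQ)_\infty(yQ)_\infty}.$$
Kronecker's identity \cite{W} reads
$$\frac{1-xy}{(1-x)(1-y)}\big(\langle E\rangle\langle E\rangle^*-1\big)=\sum_{u,v\geq1}Q^{uv}\big(x^uy^v-x^{-v}y^{-u}\big).$$
It follows that
$$\langle N\rangle=\sum_{u,v\geq1}Q^{uv}\sum_{c=0}^{u+v-1}x^{u-c}y^{v-c}.$$
The term $(i,j,u,v,c)$ has weight $a_i-a_j+(u-c)t_1+(v-c)t_2$. For $c\geq1$ this is opposite to the weight of the term $(j,i,v,u,u+v-c)$, and the two reciprocals cancel. Only the terms with $c=0$ remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:instanton}]
Since $[b_k,b_{-k}]=rk$, Theorem \ref{T:MO}(2) gives
$$\sum_nQ^n\Tr(\cM(r,n))=\cP^rU,\qquad U=\sum_dU_dQ^d=r\sum_{k\geq1}\frac{kQ^k}{1-Q^k}\log(1-z^k).$$
A point of the affine quotient $\cM_0(r,n)$ consists of a framed bundle and a cycle $\sum_i\mu_i[x_i]$ on $\C^2$. The local model there is $\prod_i\cM(r,\mu_i)$ times a vector space, and $\chi(\cM(r,m))=\mathsf p_r(m)$.

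Let $\psi_n=\pi_*1$, and let $\sigma_d:\cM_0(r,n-d)\times\C^2\to\cM_0(r,n)$ add a point with multiplicity $d$. As in the proof of Theorem \ref{T:hilb}, Lemma \ref{L:local} shows that
$$\varphi=\sum_dU_d\,(\sigma_d)_*(\psi_{n-d}\boxtimes1_{\C^2}).$$
By Lemma \ref{L:rules} and Corollary \ref{C:chern},
$$\sum_nQ^n\,\Xi(\varphi)=U\Big(\Psi_r+\frac{\hbar}{t_1t_2}\,\cP^r\Big).$$
Theorem \ref{T:main} and Lemma \ref{L:kac} complete the proof.
\end{proof}

\begin{remark}
For $r=2$ the poles $a_i-a_j+ut_1+vt_2=0$ are the zeros of the Kac determinant. At these values the Fock module of the Virasoro algebra has a singular vector of degree $uv$, the Jack function of rectangular shape \cite{MY,CJ}. Theorem \ref{T:instanton} shows that the residue at such a pole is a multiple of the trace of the genus zero operator in degree $n-uv$.
\end{remark}

\end{document}
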